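# Grafting rational curves and the Lawson homology of one-cycles on rationally connected varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a smooth projective rationally connected complex variety. We prove that the integral cycle map $L_1H_k(X)\to H_k(X,\mathbb Z)$ is an isomorphism for every $k\ge2$, as conjectured by Tian. Consequently the Kato homology of $X$ vanishes in positive degrees. The main step is to show that the space of rational maps from any curve to $X$ is acyclic. For this we graft arbitrarily many rational curves onto a family of maps, with estimates independent of their number.

## 1. Introduction

All varieties are over $\mathbb C$. Let $\mathcal Z_1(X)$ be the topological group of algebraic one-cycles on a projective variety $X$. A family of cycles sweeps out a homology class. This defines the Lawson cycle map
$$\mathrm{cl}_k:\ L_1H_k(X)=\pi_{k-2}\mathcal Z_1(X)\longrightarrow H_k(X,\mathbb Z),\qquad k\ge2 .$$

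Let $X$ be smooth, projective and rationally connected, of dimension $n\geq 1$. Tian conjectured that every $\mathrm{cl}_k$ is an isomorphism (see [HW2, §1]). The corresponding assertion for Kato homology is the statement $\mathbf{RC}(n,k)$ of [Ti]. The case $k=2$ alone consists of the integral Hodge conjecture for one-cycles and the vanishing of the Griffiths group of one-cycles.

### Previously known results

- By work of Peters [Pe] and Voineagu [Vo], $\mathrm{cl}_k\otimes\mathbb Q$ is always an isomorphism, and $\mathrm{cl}_k$ is an isomorphism for $k\ge n$. It is injective for $k=n-1$. See [HW2, §§1–2].
- Hu and Wu [HW1] proved that $\mathrm{cl}_2$ is an isomorphism, that $\mathrm{cl}_3$ and $\mathrm{cl}_4$ are surjective, and that all spherical classes lie in the image.
- In [HW2] (December 2026) they proved surjectivity for all $k$ when $X$ is a complete intersection of ample divisors in a rational homogeneous space. They record surjectivity for $5\le k<n$ as open in general.

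These results also leave injectivity open for $3\le k\le n-2$.

### New results

**Theorem A.** *For every smooth projective rationally connected $X$ and every $k\ge2$, the map $\mathrm{cl}_k:L_1H_k(X)\to H_k(X,\mathbb Z)$ is an isomorphism.*

Write $KH_a(X,A)=H^{n-a}(X,\mathcal H^n(A))$ for Kato homology.

**Corollary B.** *For such $X$ and every $m\ge2$:*

1. *$KH_a(X,\mathbb Z/m)=KH_a(X,\mathbb Z)=0$ for all $a>0$. In particular the top unramified cohomology group $H^n_{\rm nr}(X,\mathbb Z/m)$ vanishes.*
2. *The higher Chow groups of one-cycles satisfy $CH_1(X,j;\mathbb Z/m)\cong H_{j+2}(X,\mathbb Z/m)$ for all $j\ge0$.*

By contrast, unramified cohomology of unirational $n$-folds can be nonzero in each degree from $2$ to $n-1$ [Sch].

Let $C$ be a smooth connected projective curve and $Z$ a projective variety. Let $\mathcal R(C,Z)$ be the set of morphisms $C\to Z$, with the topology of convergence in measure. This topology forgets bubbles.

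**Theorem C.** *For $X$ as above, every $C$ and every $d\ge1$,*
$$\varinjlim_m\ \widetilde H_*\big(\{f\in\mathcal R(C,\mathrm{Sym}^dX):\deg f\le m\};\mathbb Z\big)=0 .$$

For $d=1$ this is an analogue, for all rationally connected targets, of Gaitsgory's contractibility theorem [Ga]. His theorem concerns affine targets covered by open subsets of affine space.

### Method

The analytic step resembles a construction of Gournay [G1]. He glues unboundedly many rational curves through necks of the form $a^0z+a^1r^2/z$. He measures the error by a supremum over the necks, so that their number does not enter the estimates. Using many bubbles to cancel a $\bar\partial$-error goes back to Donaldson [Do] and Gournay [G2]. It was developed for rationally connected varieties by Du, Guo and Xie [DGX], and in families with collapsing bubbles in [HW1].

We graft onto families that may already degenerate in an arbitrary way, and we let the neck parameters depend on the unknown (§3). No surjectivity hypothesis on the linearized equation is then needed. Rescaling and general position give Theorem C for $d=1$ (§§4–5). Induction gives all $d$ (§6). Finally, rational maps $\mathbb P^1\to\mathrm{Sym}^dX$ compute the cone of the cycle map (§7). The proofs of Theorems A and C do not use the theorems of the papers just cited.

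## 2. Families of maps to the affine cone

In §§2–4, $X\subset\mathbb P^N$ is smooth, rationally connected and contains a line. Let $\hat X\subset\mathbb C^{N+1}$ be its affine cone. Put $Y=\hat X\setminus\{0\}$ and fix $y_0\in Y$.

The manifold $Y$ is simply connected. Indeed, $X$ is simply connected [Deb, Cor. 4.18], and a fibre of $Y\to X$ contracts inside the copy of $\mathbb C^2\setminus\{0\}$ lying over the line. Fix a smooth retraction onto $Y$ from a neighbourhood of $Y$ in $\mathbb C^{N+1}$.

**Lemma 2.1.** *Each point of $Y$ has a neighbourhood $U$ and holomorphic maps $R_0,\dots,R_n:U\times\mathbb C\to\hat X$, polynomial in the second variable $t$, such that $R_i(y,0)=y$ and the vectors $\partial_tR_i(y,0)$ form a basis of $T_yY$.*

*Proof.* Every $x\in X$ equals $f(0)$ for some $f:\mathbb P^1\to X$ with $f^*T_X$ ample [Ko, IV.3.9]. Since $H^1(f^*T_X(-2))=0$, the space of morphisms is smooth at $f$ and the 1-jet at $0$ is a submersion to $TX$. So there are $n$ such curves through $x$ with independent derivatives at $0$.

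Through each of them choose a local holomorphic section $x'\mapsto f_{i,x'}$ of evaluation at $0$. Let $R_i(y,\cdot)$ be the tuple of coprime polynomials that represents $f_{i,[y]}$ and has value $y$ at $0$. Finally put $R_0(y,t)=(1+t)y$. ∎

**Lemma 2.2.** *There are integers $e,r\geq1$, a number $\varepsilon>0$ and a holomorphic map*
$$\phi:\{(y,v)\in Y\times\mathbb C^r:|v||y|^e<\varepsilon\}\to Y$$
*such that $\phi(y,0)=y$, $|\phi(y,v)|\le2|y|$, and $\partial_v\phi(y,0)$ is onto $T_yY$.*

*Proof.* A high twist of the vector bundle $TY/\mathbb C^*$ on $X$ is globally generated. So $TY$ is spanned by holomorphic vector fields $W_1,\dots,W_r$ with $W_i(\mu y)=\mu^{e+1}W_i(y)$. Let $\phi(\cdot,v)$ be the time-one flow of $\sum v_iW_i$. Then $\phi(\mu y,v)=\mu\phi(y,\mu^ev)$, and the claims follow from compactness of $\{y\in Y:|y|=1\}$. ∎

**Definition 2.3.** A *family* over a metric space $P$ is a continuous map $F:(P\times C)\setminus\Sigma\to Y$ such that:

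- $\Sigma$ is closed, and each slice $\Sigma_p\subset C$ is finite;
- each point of $\Sigma$ has a neighbourhood $P'\times D$, with $D$ a disc, on which $gF=G$ off $\Sigma$. Here $g:P'\times D\to\mathbb C$ and $G:P'\times D\to\mathbb C^{N+1}$ are continuous and holomorphic in $z\in D$, and no $g(p,\cdot)$ vanishes identically.

We call $g$ a *local denominator*. We always extend $F$, as a continuous map to $Y$, to the largest possible open set. Thus the *singular set* $\Sigma$ is determined by $F$.

A family is holomorphic in $z$ near $\Sigma$ and merely continuous elsewhere. It is *rational* if it is holomorphic in $z$ everywhere off $\Sigma$. Each $F_p$ is then a tuple of rational functions. By Rouché's theorem for the local denominators, its number of poles is locally bounded in $p$.

Families form a sheaf on $P$ and can be pulled back along continuous maps. A *homotopy* is a family over $P\times[0,1]$. Homotopies can be concatenated after making them stationary near their ends.

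## 3. Grafting

**Proposition 3.1.** *Let $F$ be a family over a compact space $P$, rational over a neighbourhood of a closed set $P_0$. Let $B\subsetneq C$ be compact, with $F=y_0$ near $P\times B$. Let $\Delta$ be a neighbourhood of $y_0$. Then $F$ is homotopic to a rational family. The homotopy can be chosen stationary over $P_0$, and nonsingular with values in $\Delta$ on $P\times[0,1]\times B$.*

The sets $P_0$ and $B$ may be empty.

*Proof.* Fix Hermitian metrics on $C$ and on all bundles that occur.

**Step 1: smoothing.** Put $\Omega=(P\times(C\setminus B))\setminus\Sigma$. The map $F$ is holomorphic in $z$ off a compact subset of $\Omega$ disjoint from $P_0\times C$. Near this subset, mollify in $z$, patch with a cutoff function smooth in $z$, and retract to $Y$. After this small homotopy, $F$ is smooth in $z$, with derivatives continuous in $(p,z)$.

Choose a compact set $K\subset\Omega$ that contains the support of $\bar\partial F$ and whose interior projects onto $P$.

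**Step 2: deformations that respect the singularities.** We construct a holomorphic vector bundle $\mathcal E$ on $C$ and holomorphic bundle maps $\gamma_p:\mathcal E\to\mathcal O_C^r$, continuous in $p$, such that
$$\gamma\text{ is surjective at the points of }K,\qquad |\gamma|\,|F|^e\text{ is bounded.}\tag{1}$$

Let $(p_0,z_0)\in K$. Around the points of $\Sigma_{p_0}$ choose small disjoint closed discs that avoid $z_0$ and carry local denominators $g$ with $g(p_0,\cdot)\neq0$ on their boundaries. For $p$ near $p_0$, their interiors contain $\Sigma_p$. The zeros of the functions $g^e$ in these discs form a continuous family of effective divisors $D_p$ of constant degree.

Take a line bundle $L$ of large degree. The restrictions $H^0(L)\to H^0(L|_{D_p})$ are surjective. They vary continuously, being given by remainders modulo Weierstrass polynomials. Also $L(-D_{p_0})$ has no base points. So there are sections $\sigma_p\in H^0(L(-D_p))$, continuous for $p$ near $p_0$, with $\sigma_{p_0}(z_0)\ne0$.

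Multiply $\sigma$ by a cutoff function of $p$. By the maximum principle $\sigma/g^e$ is bounded in the discs, so $|\sigma||F|^e$ is bounded. Finitely many such maps $\sigma:L^{-1}\to\mathcal O_C$ have no common zero on $K$. Their sum, repeated $r$ times, gives (1).

For small $\delta$, for $(p,z)\notin\Sigma$, and for $v\in\mathcal E_z$ with $|v|\le\delta$, define
$$\Phi(p,z,v)=\phi(F(p,z),\gamma_p(z)v),\qquad A=\partial_v\Phi,\qquad b=\partial_y\phi(F,\gamma v)\,\bar\partial F .$$
If $w$ is a small $W^{1,4}$ section of $\mathcal E$ and $u(z)=\Phi(p,z,w(z))$, then
$$\bar\partial u=b+A\,\bar\partial w\quad\text{off }\Sigma_p.\tag{2}$$

**Step 3: the linear operator.** Put $\mathsf H=H^1(C,\mathcal E)$. Write $[\omega]\in\mathsf H$ for the class of an $\mathcal E$-valued $(0,1)$-form $\omega$. By Serre duality and the identity theorem, smooth forms supported in any given disc surject onto $\mathsf H$.

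A partition of unity on $P$ therefore gives linear maps $\theta_p$ from $\mathsf H$ to smooth forms, continuous in $p$, with $[\theta_p\lambda]=\lambda$ and with $(\theta_p\lambda)(z)=0$ for $(p,z)\notin K$.

Let $T_0$ be a bounded right inverse of $\bar\partial:W^{1,4}\to\{\omega\in L^4:[\omega]=0\}$. Let $\mathfrak B=C^{1/4}(C,\mathcal E)\oplus\mathsf H$, where $C^{1/4}$ denotes Hölder sections. Define $T_p:L^4\to\mathfrak B$ by
$$T_p\omega=\big(T_0(\omega-\theta_p[\omega]),\,-[\omega]\big).$$
Then
$$(w,\lambda)=T_p\omega\quad\Longrightarrow\quad\bar\partial w=\theta_p\lambda+\omega.\tag{3}$$
The inclusion $W^{1,4}\subset C^{1/4}$ is compact. Hence $T_p$ takes weakly null sequences to norm null sequences, uniformly in $p$.

**Step 4: decomposing the error along rational curves.** Cover $K$ by finitely many open sets $O_\alpha\Subset\Omega$ such that:

- $\gamma$ is surjective on $\overline O_\alpha$;
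- $\overline O_\alpha$ projects into the domain of a holomorphic coordinate $\zeta_\alpha$ on $C$;
- $F(\overline O_\alpha)$ lies in an open set $U_\alpha$ with maps $R_{\alpha,i}$ as in Lemma 2.1.

Choose continuous functions $\beta_\alpha$, compactly supported in $O_\alpha$, with sum $1$ on $K$. For $k=(\alpha,i)$, write $O_k,\zeta_k,\beta_k$ for $O_\alpha,\zeta_\alpha,\beta_\alpha$.

Shrink $\delta$ so that $\Phi$ takes values in a compact subset of $U_\alpha$ over $\overline O_\alpha$. For $y$ near this compact set and small $t$, put
$$V_k(y,t)=(\partial_yR_k(y,t))^{-1}\partial_tR_k(y,t)\in T_yY .$$
After shrinking $\delta$ again, $A$ has a right inverse $\Lambda$ over $\bigcup\overline O_\alpha$ that is continuous and holomorphic in $v$. To obtain it, invert the restriction of $A(p,z,v)$ to $(\ker A(p,z,0))^\perp$.

The form $b+A\theta_p\lambda$ vanishes off $K$. Expand $-\beta_\alpha(b+A\theta_p\lambda)$ in the frame $V_{\alpha,i}(\Phi,0)\,d\bar\zeta_\alpha$. This gives
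$$b+A\theta_p\lambda+\sum_k a_k\,V_k(\Phi,0)\,d\bar\zeta_k=0.\tag{4}$$
The scalar functions $a_k(p,z,v,\lambda)$ are continuous, holomorphic in $(v,\lambda)$, and zero for $(p,z)\notin\operatorname{supp}\beta_k$. They also vanish when $p\in P_0$ and $\lambda=0$.

**Step 5: the necks.** For small $h>0$, partition $C$ into the Voronoi cells $C_j$ of a maximal $h$-separated set. Each cell has diameter at most $2h$ and contains a disc of radius $h/2$.

Consider the pairs $(j,k)$ for which $C_j$ meets the projection of $\operatorname{supp}\beta_k$. For some $c>0$ independent of $h$, we can choose pairwise disjoint closed discs
$$D_{jk}=\{|\zeta|\le ch\}\subset C_j,\qquad \zeta=\zeta_k-\zeta_k(z_{jk}),$$
with centres $z_{jk}$. Fix a smooth function $\chi$ equal to $1$ on $[0,\frac12]$ and to $0$ near $[1,\infty)$. Put
$$\psi_{jk}=-\frac{\operatorname{area}(C_j)}{\pi}\,\frac{\chi(|\zeta|/ch)}{\zeta},$$
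with area measured in the coordinate $\zeta_k$.

Away from the pole, $\bar\partial\psi_{jk}=\eta_{jk}\,d\bar\zeta_k$, where $\eta_{jk}$ is a smooth function supported in the annulus $ch/2\le|\zeta|\le ch$. Computing in polar coordinates gives, uniformly in $j,k,h$,
$$\eta_{jk}=O(1),\qquad \psi_{jk}=O(h)\text{ on this annulus},\qquad\int_{C_j}(1-\eta_{jk})\,d\mathrm{area}=0.\tag{5}$$

**Step 6: the fixed point.** For $(w,\lambda)$ in the open $\delta$-ball of $\mathfrak B$, put
$$u(z)=\Phi(p,z,w(z)),\qquad c_{jk}=a_k(p,z_{jk},w(z_{jk}),\lambda),\qquad\tau_{jk}=c_{jk}\psi_{jk},$$
$$\mathcal N_h(p,w,\lambda)=\sum_k\Lambda\Big(a_kV_k(u,0)-\sum_jc_{jk}\eta_{jk}V_k(u,\tau_{jk})\Big)d\bar\zeta_k .$$
Here $\Lambda$ and $a_k$ are evaluated at $v=w(z)$. A term is read as zero where its scalar coefficient vanishes.

For small $h$, any cell $\{p\}\times C_j$ that meets $\operatorname{supp}\beta_k$ lies in $O_k$. Together with (5), this shows that $\mathcal N_h$ is well defined. As a map to $L^4$, it is continuous in $p$ and holomorphic in $(w,\lambda)$. Because the discs are disjoint, it is bounded in $L^\infty$ independently of $h$, and hence of the number of necks.

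We claim that
$$\sup_{p,w,\lambda}\|T_p\mathcal N_h(p,w,\lambda)\|_{\mathfrak B}\longrightarrow0\quad\text{as }h\to0.\tag{6}$$
The sections $M_k=a_k\Lambda V_k(u,0)$ of $\mathcal E$ are uniformly bounded and equicontinuous as $(p,w,\lambda)$ varies, since $w$ is bounded in $C^{1/4}$. On the support of $\eta_{jk}$ we have $a_k-c_{jk}=o(1)$ and $\tau_{jk}=O(h)$. Thus, uniformly in the supremum norm,
$$\mathcal N_h=\sum_kM_k\Big(1-\sum_j\eta_{jk}\Big)d\bar\zeta_k+o(1).$$
Pair this with a continuous test section and integrate cell by cell. By equicontinuity and (5), the cell $C_j$ contributes $o(1)\operatorname{area}(C_j)$. So $\mathcal N_h$ tends weakly to zero in $L^4$ along every sequence of arguments with $h\to0$. Step 3 now gives (6).

By (6) and the Cauchy estimates, for small $h$ the map $T_p\mathcal N_h(p,\cdot)$ is a contraction of the closed $\delta/2$-ball, uniformly in $p$. Its fixed point $(w_p,\lambda_p)$ is continuous in $p$ and tends uniformly to $0$ with $h$. It equals $0$ for $p\in P_0$, since then $\mathcal N_h(p,0,0)=0$. At the fixed point, (2), (3) and (4) give
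$$\bar\partial u=-\sum_{j,k}c_{jk}\eta_{jk}V_k(u,\tau_{jk})\,d\bar\zeta_k.\tag{7}$$

**Step 7: the homotopy.** First deform $F$ to $u$ through $u_s=\Phi(p,z,sw_p(z))$, for $0\le s\le1$. This is a family. Indeed, near $\Sigma$ both $F$ and $w_p$ are holomorphic in $z$, and $|u_s|\le2|F|$. So if $g$ is a local denominator of $F$, then $gu_s$ extends holomorphically in $z$. The extension is jointly continuous by Cauchy's formula.

Next put
$$\tilde F_s=\begin{cases}R_k(u,s\tau_{jk})&\text{on }D_{jk},\text{ if }c_{jk}\ne0,\\ u&\text{otherwise.}\end{cases}$$
The first formula is valid on the open set of $p$ with $\{p\}\times D_{jk}\subset O_k$, which contains the support of $p\mapsto c_{jk}$. On the annuli, $\tilde F_s$ takes values in $Y$ by (5).

By (7), $u$ is holomorphic on the inner discs $|\zeta|<ch/2$. Since $R_k$ is polynomial in $t$, a fixed power of $\zeta$ is a local denominator for $\tilde F_s$ there. The zeros of $\tilde F_s$ in an inner disc are finite in number, because there are none on its boundary. So $\tilde F_s$ is a homotopy of families.

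The map $\tilde F_1$ is meromorphic on the inner discs. Outside the discs $D_{jk}$ it is holomorphic off $\Sigma$, by (7). On the annuli, (7) gives
$$\bar\partial\tilde F_1=\partial_yR_k\cdot\big(\bar\partial u+V_k(u,\tau_{jk})\,\bar\partial\tau_{jk}\big)=0 .$$
As $\tilde F_1$ is locally $W^{1,4}$ off its singular set, it is rational.

Both homotopies are stationary over $P_0$. On $B$, the first stays in $\Delta$ for small $h$, and the second is stationary. ∎

## 4. Contracting families

Let $D\subset C$ be open. A family is *supported in $D$ at $p$* if it equals $y_0$ on a neighbourhood of $\{p\}\times(C\setminus D)$ in $P\times C$. This is an open condition on $p$. The family is *supported in $D$* if the condition holds at every $p$.

**Lemma 4.1.** *Let $P$ be compact. Let $D$ be a finite disjoint union of open sets biholomorphic to the unit disc.*

1. *Every family over $P$ supported in $D$ is homotopic to the constant $y_0$, by a homotopy supported in $D$.*
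2. *Let a family supported in $D$ be given near a closed set $P_0\subset P$. Then it agrees near $P_0$ with a family over $P$ supported in $D$.*

*Proof.* (1) Treat each component of $D$ separately, and identify it with $\{|z|<1\}\subset\mathbb P^1$. Extend the family by $y_0$ to $\mathbb P^1$. For some $\rho<1$ it equals $y_0$ near $P\times B$, where $B=\{|z|\ge\rho\}\cup\{\infty\}$. Let $\Delta$ be a coordinate ball centred at $y_0$. Proposition 3.1 deforms the family to a rational family $\tilde F$, keeping the values on $B$ in $\Delta$.

Now consider $\tilde F(p,z/t)$ for $0<t\le1$, extended by $\tilde F(p,\infty)$ at $t=0$. We check that this is a homotopy. Locally in $p$, the Weierstrass polynomials of local denominators give $\tilde F_p=G_p/g_p$. Here $g_p$ is monic of some degree $m$, $G_p$ is a polynomial of degree at most $m$, and both are continuous in $p$. Then
$$\tilde F(p,z/t)=\frac{t^mG_p(z/t)}{t^mg_p(z/t)} .$$
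Numerator and denominator extend continuously to $t=0$, where the denominator is $z^m$.

Finally, move the constants $\tilde F(p,\infty)$ radially to $y_0$ in $\Delta$.

Throughout the concatenated homotopy, the values on $B$ lie in $\Delta$. In the coordinates of $\Delta$, multiply these values by a cutoff function of $|z|$ equal to $1$ near $\rho$ and to $0$ near $[1,\infty]$. This leaves both ends unchanged and gives a homotopy supported in the unit disc.

(2) Apply (1) over a compact neighbourhood $P'$ of $P_0$. We get a homotopy $J_t$ with $J_0=y_0$ and with $J_1$ the given family. Take $J_{\kappa(p)}(p,\cdot)$, where $\kappa:P\to[0,1]$ equals $1$ near $P_0$ and is supported in the interior of $P'$. ∎

The next proof begins with a dual-skeleton argument in the style of Eilenberg's extension theorem.

**Proposition 4.2.** *Every family $F$ over a compact set $P\subset\mathbb R^q$ is homotopic to the constant $y_0$. If $F$ is rational, the homotopy can be chosen rational.*

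*Proof.* A *disc system* will mean a finite union of small, strongly convex, open geodesic discs in $C$ with disjoint closures. A finite intersection of disc systems is a finite disjoint union of small convex open sets, so Lemma 4.1 applies to it.

**Step 1.** *There are compact sets $P_i$, finite in number and covering $P$, and disc systems $D_i$, such that $F$ is nonsingular and null-homotopic as a map to $Y$ on a neighbourhood of*
$$E=\bigcup_iP_i\times(C\setminus D_i).$$

Since $\Sigma$ is closed with finite slices, there is a set $E'=\bigcup_a P'_a\times(C\setminus D'_a)$ of this form disjoint from $\Sigma$. Let $E''$ be a compact neighbourhood of $E'$ disjoint from $\Sigma$.

Choose a continuous finite-to-one map $\nu:C\to\mathbb R^2$. For example, compose a nonconstant meromorphic function with a linear projection of the round sphere. Take a fine cubical grid in $\mathbb R^{q+2}$, rotated so that every $q$-dimensional face projects injectively to $\mathbb R^q$. Let $\Sigma'\subset P\times C$ be the preimage of its $q$-skeleton under $\mathrm{id}\times\nu$. It is closed and has finite slices.

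The complement of the $q$-skeleton is covered by the open cubes and by pairwise disjoint small neighbourhoods of the open facets. This cover has multiplicity at most two. The map $\mathrm{id}\times\nu$ is finite-to-one on a compact space. So for every $\epsilon>0$, the preimage of any sufficiently small open set is a finite disjoint union of open sets of diameter less than $\epsilon$.

Thus $O=\operatorname{int}(E'')\setminus\Sigma'$ has a finite open cover $\{O_j\}$ of multiplicity at most two. For a fine enough grid, $F$ has arbitrarily small oscillation on each $O_j$.

Pick $x_j\in F(O_j)$ and a subordinate partition of unity $\kappa_j$. Then $F|_O$ is homotopic to the retraction to $Y$ of $\sum\kappa_jx_j$. The latter map factors through the nerve of the cover, which is a graph. Since $Y$ is simply connected, $F|_O$ is null-homotopic.

For $p\in P'_a$, enlarge the discs of $D'_a$ slightly so that their boundaries miss $\Sigma'_p$. Then add tiny discs around the points of $\Sigma'_p$ not yet covered. The resulting disc system $D$ satisfies $\{p\}\times(C\setminus D)\subset O$. The same inclusion holds over a compact neighbourhood of $p$. Compactness of $P$ completes Step 1.

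Cut off the null-homotopy by a function that is compactly supported in $O$ and equals $1$ near $E$. After this homotopy of families, we may assume that $F=y_0$ near $E$.

**Step 2.** Put $\tilde P=P\times[0,1]$ and $\tilde P_i=P_i\times[0,1]$. Call a family *good at $x\in\tilde P$* if it is supported in $D_i$ at $x$ whenever $x\in\tilde P_i$. The families $F$ and $y_0$ define a good family near $A_0=P\times\{0,1\}$. We extend it to $\tilde P$.

List the nonempty sets of indices as $I_1,I_2,\dots$, in order of nonincreasing cardinality. Put
$$\tilde P_I=\bigcap_{i\in I}\tilde P_i,\qquad D_I=\bigcap_{i\in I}D_i,\qquad A_l=A_{l-1}\cup\tilde P_{I_l}.$$
Suppose an extension $J$ is defined near $A_{l-1}$ and is good at its points. Let $I=I_l$. Near $A_{l-1}\cap\tilde P_I$, the family $J$ is supported in $D_I$. By Lemma 4.1(2), it agrees near that set with a family $J'$ over $\tilde P$ supported in $D_I$.

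The germ of $J$ along $A_{l-1}$ and the germ of $J'$ along $\tilde P_I$ glue to a family near $A_l$. By the ordering, a point of $\tilde P_I\setminus A_{l-1}$ lies in no $\tilde P_i$ with $i\notin I$. So the glued family is good at all points of $A_l$. The last $A_l$ is $\tilde P$, and we obtain the required homotopy.

If $F$ is rational, make the full homotopy from $F$ to $y_0$ stationary near its ends. Then apply Proposition 3.1 over $P\times[0,1]$, relative to $P\times\{0,1\}$, with $B=\emptyset$. ∎

## 5. The space of rational maps

Let $Z\subset\mathbb P^N$ be any projective variety, possibly reducible, and write $\mathcal R(Z)=\mathcal R(C,Z)$. Fix a point $o\in C$. Let
$$Q_l(Z)\subset\mathbb P\big(H^0(C,\mathcal O(lo))^{N+1}\big)$$
be the projective variety of tuples satisfying the equations of $Z$. Let $\mathcal R_l(Z)$ be its image in $\mathcal R(Z)$.

The map $Q_l\to\mathcal R_l$ is continuous, because convergent tuples give maps that converge pointwise off a finite set. So $\mathcal R_l$ is compact, and it is the quotient of $Q_l$ by a Zariski closed equivalence relation. By [Br] such a quotient is a compact semialgebraic set, hence a polyhedron.

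Maps in $\mathcal R_l$ have degree at most $l$. By Riemann–Roch, $\mathcal R_l$ contains all maps of degree at most $l-\operatorname{genus}(C)$. Call a set of maps *bounded* if their degrees are bounded. This notion does not depend on the embedding, and morphisms of projective varieties preserve it.

Fix a coefficient field $\mathbb F$. For a closed subset $\mathcal A\subset\mathcal R(Z)$ put
$$\mathbf H_i(\mathcal A)=\varinjlim_l H^i(\mathcal A\cap\mathcal R_l;\mathbb F)^\vee,$$
using sheaf cohomology, and similarly for pairs. Any cofinal system of bounded compact sets gives the same groups. Call $\mathcal A$ *acyclic* if these groups are those of a point, for every $\mathbb F$.

Since the $\mathcal R_l$ are polyhedra, the universal coefficient theorem shows that Theorem C is equivalent to the acyclicity of $\mathcal R(\mathrm{Sym}^dX)$.

**Proof of Theorem C for $d=1$.** The space $\mathcal R(X)$ is a retract of $\mathcal R(X\times\mathbb P^1)$. Using a Segre embedding, we may therefore assume that $X$ contains a line.

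Let $S_l$ be the unit sphere in the affine cone over $Q_l(X)$. Its points are tuples of rational functions, and they form a rational family over $S_l$. By Proposition 4.2, this family is homotopic to a constant through a rational family. A rational family over a compact space defines a continuous map to $\mathcal R(X)$ with bounded image. Hence $S_l\to\mathcal R_{l'}$ is null-homotopic for some $l'\ge l$.

Fix $i$ and $m$. The fibre of $S_l\to\mathcal R_l$ over $f$ is the unit sphere of $H^0(\mathcal O(lo)\otimes f^*\mathcal O(-1))$. Its dimension tends to infinity with $l$, uniformly for $f\in\mathcal R_m$. By the Vietoris–Begle theorem, for large $l$ the group $\widetilde H^i(\mathcal R_m)$ injects into the reduced cohomology of the preimage of $\mathcal R_m$ in $S_l$. It follows that $\widetilde H^i(\mathcal R_{l'})\to\widetilde H^i(\mathcal R_m)$ is zero. ∎

## 6. Symmetric powers

**Lemma 6.1.** *Let $f:Z\to Z'$ be a morphism of projective varieties. Let $W'\subset Z'$ be closed and put $W=f^{-1}(W')$. Suppose that the fibres of $\mathcal R(Z)\to\mathcal R(Z')$ over points outside $\mathcal R(W')$ are acyclic. Then*
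$$\mathbf H_*(\mathcal R(Z),\mathcal R(W))\xrightarrow{\ \sim\ }\mathbf H_*(\mathcal R(Z'),\mathcal R(W')).$$

*Proof.* Fix $m$. Put $B=\mathcal R_m(Z')$, $B^\circ=B\setminus\mathcal R(W')$ and $Q=Q_m(Z')$. Let $A_l\subset\mathcal R_l(Z)$ be the preimage of $B$, with its proper map $f_l:A_l\to B$.

We first show that the pullback of $R^if_{l*}\mathbb F$ to $Q$ is algebraically constructible. The space $A_l\times_BQ$ is a quotient of
$$T=Q_l(Z)\times_{\mathcal R(Z')}Q.$$
This $T$ is a projective variety: it is cut out by substituting the two tuples into bihomogeneous equations of the graph of $f$. The equivalence relation on $T$ is Zariski closed. So the terms $T_a$ of the Čech nerve of $T\to A_l\times_BQ$ are projective varieties over $Q$.

Proper base change and cohomological descent for proper surjections [Del, §5.3] give a spectral sequence from the constructible sheaves $R^b(T_a\to Q)_*\mathbb F$ to the pullback of $R^{a+b}f_{l*}\mathbb F$. This proves constructibility.

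Let $\mathcal F_l$ be one of the following inverse systems of sheaves on $B^\circ$: the sheaves $R^if_{l*}\mathbb F$ with $i>0$, or the kernels or the cokernels of $\mathbb F\to f_{l*}\mathbb F$. The stalks are finite dimensional. By hypothesis, at any given point the map $\mathcal F_{l'}\to\mathcal F_l$ vanishes for large $l'$.

Fix $l$. The loci where these maps are nonzero pull back to a decreasing sequence of constructible subsets of $Q$ with empty intersection. Since $\mathbb C$ is uncountable, one of these subsets is empty. Thus $\mathcal F_{l'}\to\mathcal F_l$ is zero for large $l'$.

The Leray spectral sequence with compact supports now gives
$$\varinjlim_lH_c^*(f_l^{-1}B^\circ)^\vee\cong H_c^*(B^\circ)^\vee .$$
Take the colimit over $m$. ∎

For a quasi-projective variety $U$, choose a projective variety $\bar U$ containing it as an open subset, and put
$$h_*(U)=\mathbf H_*(\mathcal R(\bar U),\mathcal R(\bar U\setminus U)).$$
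Any two choices of $\bar U$ are dominated by a third. So by Lemma 6.1, $h_*(U)$ is independent of the choice. Put $\mathbf K=\mathbb C(C)$, so that $U(\mathbf K)=\mathcal R(\bar U)\setminus\mathcal R(\bar U\setminus U)$. We have three properties.

**(a)** For closed $W\subset U$ there is a long exact sequence
$$\cdots\to h_i(W)\to h_i(U)\to h_i(U\setminus W)\to h_{i-1}(W)\to\cdots.$$
This is the sequence of a triple.

**(b)** A proper morphism $U\to U'$ whose fibres on $\mathbf K$-points are acyclic induces an isomorphism on $h_*$. This is Lemma 6.1.

**(c)** Suppose that the reduced fibre of $V\to U$ over every scheme point is an affine space of positive dimension over the residue field. Then $h_*(V)=0$.

To prove (c), note that $\mathcal R(\mathbb P^1)$ is acyclic by §5. By (b), $h_*(U\times\{\infty\})\to h_*(U\times\mathbb P^1)$ is an isomorphism. So $h_*(U\times\mathbb A^1)=0$ for every $U$. In general, $V_{\rm red}$ is a product with an affine space over some nonempty open subset of $U$. Conclude by (a) and noetherian induction.

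**Proof of Theorem C.** We use induction on $d$, for all curves $C$ at once. Let $d\ge2$, and put
$$V=\Big\{\sum_{i=1}^d[x_i,t_i]\in\mathrm{Sym}^d(X\times\mathbb A^1):\ \sum_it_i=0\Big\}.$$

First project $V$ to $\mathrm{Sym}^dX$. A point with residue field $\kappa$ is a zero-cycle $\sum m_i[x_i]$ on $X_\kappa$. The reduced fibre over it is the trace-zero hyperplane in
$$\prod_i\operatorname{Res}_{\kappa(x_i)/\kappa}\mathrm{Sym}^{m_i}\mathbb A^1\cong\mathbb A^d_\kappa.$$
By (c), $h_*(V)=0$.

Next consider the proper map
$$\psi:V\to\mathbb A^{d-1},\qquad \sum[x_i,t_i]\mapsto\prod(t-t_i).$$
Here $\mathbb A^{d-1}$ is the space of monic polynomials of degree $d$ whose roots sum to zero, with origin $t^d$. We have $\psi^{-1}(0)=\mathrm{Sym}^dX$.

A nonzero $\mathbf K$-point of $\mathbb A^{d-1}$ is a polynomial $\prod q_i^{m_i}$, with the $q_i$ distinct, monic and irreducible. Every $m_i$ is less than $d$, since otherwise all roots would be equal, hence zero. Let $\pi_i:C_i\to C$ be the cover with function field $\mathbf K[t]/(q_i)$, and let $t_i$ be the class of $t$. By Galois descent of zero-cycles, the fibre of $V(\mathbf K)$ over this point is in bijection with
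$$\prod_i\mathcal R(C_i,\mathrm{Sym}^{m_i}X).$$
The bijection sends $(f_i)$ to the map $z\mapsto\sum_i\sum_{y\in\pi_i^{-1}(z)}f_i(y)\times\{t_i(y)\}$.

This bijection is continuous for convergence in measure. For the natural polarizations of the symmetric powers of $X$ and $X\times\mathbb P^1$, the degree of the image is $\sum\deg f_i$ plus a constant. So bounded sets correspond, and by compactness the bijection is a homeomorphism on closed bounded sets. By induction and the Künneth formula, the fibre is acyclic.

Now use (a) with $h_*(V)=0$, then (b), then (a) with $h_*(\mathbb A^{d-1})=0$:
$$h_i(\mathrm{Sym}^dX)\cong h_{i+1}(V\setminus\psi^{-1}(0))\cong h_{i+1}(\mathbb A^{d-1}\setminus\{0\})\cong h_i(\mathrm{point}).$$
Thus $\mathcal R(\mathrm{Sym}^dX)$ is acyclic. ∎

## 7. One-cycles

Let $\mathcal C_1(Z)$ be the Chow monoid of effective one-cycles on a projective variety $Z$. For a simplicial commutative monoid $M$, let $M^+$ be its levelwise group completion. For a topological commutative monoid $M$, put $\mathbf G(M)=(\operatorname{Sing}M)^+$. We use the following standard facts.

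**(F1)** For a simplicial commutative monoid, $H_*(M^+)=H_*(M)[\pi_0(M)^{-1}]$ (Quillen [FM, Appendix Q]). In particular, group completion preserves weak equivalences.

**(F2)** One has $L_1H_k(X)=\pi_{k-2}\mathbf G(\mathcal C_1(X))$. Localization, homotopy invariance and the Dold–Thom theorem give
$$\pi_k\Big(\mathbf G(\mathcal C_1(\mathbb P^1\times X))\big/\mathbf G(\mathcal C_1(\{\infty\}\times X))\Big)=L_1H_{k+2}(\mathbb A^1\times X)\cong H_k(X,\mathbb Z).$$
Under this identification, $\mathrm{cl}_k$ is induced by the pairing $(z,c)\mapsto\{z\}\times c$ and the fundamental class of $\mathbb P^1$. This is the Friedlander–Gabber description of the $s$-map. See [FG, §§1–2], [FM] and [LF].

**Proof of Theorem A.** Put $\mathcal C=\mathcal C_1(\mathbb P^1\times X)$. Let $\mathcal C_d$ consist of the cycles of degree $d$ over $\mathbb P^1$. Then $\mathcal V=\mathcal C_0$ is the monoid of vertical cycles. The *height* of a cycle will mean its degree with respect to $\mathcal O_X(1)$.

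**Step 1.** *The quotient $\mathbf G(\mathcal C)/\mathbf G(\mathcal V)$ has no homotopy in positive degrees.*

Taking the generic fibre defines a map
$$\rho:\mathcal C_d\to\mathcal R(\mathbb P^1,\mathrm{Sym}^dX).$$
It is continuous. Indeed, let $c_j\to c$. By continuity of proper intersections, the slices of $c_j$ over $z$ converge to the slice of $c$, unless $z$ lies under one of the finitely many vertical components of $c$.

Each map $f$ corresponds to a unique cycle $c_f$ without vertical components, and the height of $c_f$ is $\deg f$. Moreover $\rho^{-1}(f)=c_f+\mathcal V$.

Consider the bar construction $\mathcal B_q=\mathcal C\times\mathcal V^q$. It is the nerve of $\mathcal C$ for the order in which $c\le c'$ means $c'\in c+\mathcal V$. Let $\mathcal B(d,m)$ be the nerve of the part of $\mathcal C_d$ of height at most $m$. Its terms are projective varieties, and its nondegenerate simplices have dimension at most $m$. So its realization is compact, and the skeletal filtration shows that its sheaf cohomology and singular cohomology agree.

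The map $\rho$ induces a continuous surjection
$$|\mathcal B(d,m)|\to\{f\in\mathcal R(\mathbb P^1,\mathrm{Sym}^dX):\deg f\le m\}.$$
The fibre over $f$ is the realization of a compact ordered space with least element $c_f$, so it is contractible. By the Vietoris–Begle theorem, the surjection is an isomorphism on cohomology. Let $m\to\infty$ and apply Theorem C; the case $d=0$ is trivial. We find that the part of $\mathcal B$ of each degree $d$ has the homology of a point.

By (F1), the group completion of the simplicial monoid $\operatorname{diag}\operatorname{Sing}\mathcal B$ has the homology of the discrete set $\mathbb Z$. Being a simplicial abelian group, it has no higher homotopy. This group completion is the diagonal of $q\mapsto\mathbf G(\mathcal C)\oplus\mathbf G(\mathcal V)^q$, which is the mapping cone of the injection $\mathbf G(\mathcal V)\to\mathbf G(\mathcal C)$. This proves Step 1.

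**Step 2.** *Computation of $\mathbf G(\mathcal V)$.*

Put $M=\mathcal C_1(X)$. Let $\Theta$ be a finite simplicial set with $|\Theta|=\mathbb P^1$ and with $\infty$ as a vertex. A vertical cycle is a finitely supported function $\mathbb P^1\to M$. As in McCord's construction [Mc], the formula
$$\big((c_\sigma)_{\sigma\in\Theta_q},t\big)\longmapsto\sum_\sigma\{\sigma(t)\}\times c_\sigma,$$
with $t$ in the standard $q$-simplex, defines a continuous bijection $|q\mapsto M^{\Theta_q}|\to\mathcal V$. The part of the source of each given height is compact, so this is a homeomorphism.

Hence $\operatorname{diag}\big(q\mapsto(\operatorname{Sing}M)^{\Theta_q}\big)\to\operatorname{Sing}\mathcal V$ is a weak equivalence of simplicial commutative monoids. By (F1), the pairing $(z,c)\mapsto\{z\}\times c$ induces a weak equivalence
$$\mathbb Z[\Theta]\otimes\mathbf G(M)\to\mathbf G(\mathcal V).$$

**Step 3.** Divide by the cycles lying over $\infty$. By Steps 1 and 2, the map
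$$\big(\mathbb Z[\Theta]/\mathbb Z[\infty]\big)\otimes\mathbf G(M)\longrightarrow\mathbf G(\mathcal C)\big/\mathbf G(\mathcal C_1(\{\infty\}\times X))$$
is an isomorphism on $\pi_k$ for $k\ge1$. Multiplication by the fundamental class of $\mathbb P^1$ identifies $\pi_{k-2}\mathbf G(M)=L_1H_k(X)$ with $\pi_k$ of the source. By (F2), $\pi_k$ of the target is $H_k(X,\mathbb Z)$ and the map is $\mathrm{cl}_k$. ∎

**Proof of Corollary B.** Since $H_1(X,\mathbb Z)=0$, Theorem A and the five lemma show that $L_1H_k(X;\mathbb Z/m)\to H_k(X,\mathbb Z/m)$ is an isomorphism for all $k\ge1$. Here Lawson groups in degrees below two are zero.

Part (2) follows from the Suslin–Voevodsky comparison $CH_1(X,k-2;\mathbb Z/m)\cong L_1H_k(X;\mathbb Z/m)$ [SV]. This comparison and the norm residue theorem also give the exact sequence
$$L_1H_a(X;\mathbb Z/m)\to H_a(X,\mathbb Z/m)\to KH_a(X,\mathbb Z/m)\to L_1H_{a-1}(X;\mathbb Z/m)\to H_{a-1}(X,\mathbb Z/m);$$
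see [HW2, §2.1]. Hence $KH_a(X,\mathbb Z/m)=0$ for $a>0$.

By [CTV, Thm. 3.1], the sheaf $\mathcal H^n(\mathbb Z)$ is torsion free, and its quotient by $m$ is $\mathcal H^n(\mathbb Z/m)$. So $KH_a(X,\mathbb Z)$ is divisible for $a>0$. Since $CH_0(X)=\mathbb Z$, this group has finite exponent [CTV, Prop. 3.3]. It therefore vanishes. ∎
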